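# Triangle inequalities in compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the possible vector-valued side lengths of polygons in every compact simply connected symmetric space. They form a convex polytope, and we list its facets without redundancy by a recursion on the restricted root system. In particular we solve Klyachko's problem on the Jordan angles between three subspaces, and we find the exact range in which Neretin's conjecture on these angles holds. The proofs rest on a real convexity theorem for quasi-Hamiltonian spaces with an arbitrary involution, which Schaffhauser conjectured, and on a Maslov index computation. The same method gives the facets of Meinrenken's polytopes for twisted conjugacy classes.

## 1. Introduction

Let $U$ be a compact, connected, simply connected Lie group with an involution $\sigma$. Put $K=U^\sigma$, $\mathfrak u=\mathfrak k\oplus\mathfrak p$ and $X=U/K$, with base point $o$. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian. Normalize the restricted roots $\alpha\in R$ so that $\operatorname{ad}y$, for $y\in\mathfrak a$, acts by $2\pi i\alpha(y)$ on a root space of complex dimension $m_\alpha$. Let
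$$A=\{y\in\mathfrak a: 0\le\alpha(y)\le1\text{ for all }\alpha>0\},$$
with interior $A^\circ$. Every pair $(x,x')$ in $X$ is $U$-equivalent to $(o,e^{\eta/2}o)$ for a unique $\eta=:\mathbf d(x,x')\in A$. For $n\ge3$, the problem is to describe
$$\mathcal P_n(X)=\{(\mathbf d(x_1,x_2),\dots,\mathbf d(x_n,x_1)):x_i\in X\}\subset A^n .$$
Equivalently, $\eta\in\mathcal P_n(X)$ if and only if $1\in Ke^{\eta_1/2}K\cdots Ke^{\eta_n/2}K$.

### Previous results

For flat and noncompact symmetric spaces, the analogous problem was solved by O'Shea–Sjamaar [OS] and Kapovich–Leeb–Millson [KLM]. See Paradan [Par] for recent refinements.

When $X$ is a group $G$, the set $\mathcal P_n(G)$ is the multiplicative eigenvalue polytope. Its inequalities were found through quantum Schubert calculus by Agnihotri–Woodward [AW], Belkale [Be1] and Teleman–Woodward [TW]. The irredundant list is due to Belkale–Kumar [BK]; see also Ressayre [Re]. A recursive description is known for $SU(N)$ [Be2], and [BK] poses the problem of finding one for general $G$. For twisted conjugacy classes, Meinrenken [Me] proved convexity and asked for the inequalities.

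Falbel–Wentworth [FW] treated $U(N)/O(N)$. Schaffhauser [Sc] proved a real convexity theorem for group-valued moment maps when $\operatorname{rank}X=\operatorname{rank}U$, and conjectured it in general [Sc, §3.1]. Pawlowski [Paw] recently studied when a product of two double cosets is all of $U$.

For Grassmannians, Neretin [Ne] proved Lidskii-type inequalities for Jordan angles and conjectured that the complete list is the Horn–Klyachko list. Zhang–Qiu [ZQ] showed that the subadditive singular value inequalities also hold for angles. Klyachko [Kl, §5.2] presented the question as unresolved in his ICM address and suggested that "quantum" inequalities should appear.

### Results

**Theorem A.** *A point $\eta\in A^n$ lies in $\mathcal P_n(X)$ if and only if some $U$-conjugates of $e^{\eta_1},\dots,e^{\eta_n}$ have product $1$. The set $\mathcal P_n(X)$ is a convex polytope with nonempty interior in $\mathfrak a^n$.*

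So the inequalities of [TW] for $U$, restricted to $A^n$, define $\mathcal P_n(X)$. The restricted list is redundant in general. The next theorem gives the minimal list.

Let $W$ be the Weyl group of $R$ and $\Lambda$ its coroot lattice. Let $\widetilde{\mathcal P}_n(X)\subset\mathfrak a^n$ be the union of the images of $\mathcal P_n(X)$ under $(W\ltimes\Lambda)^n$. Let $\xi$ be a fundamental coweight of $R$, with stabilizer $W_\xi$. The commutator subgroup $U'$ of the centralizer of $\xi$ is simply connected. The symmetric space $X_\xi=U'/(K\cap U')$ has Cartan subspace $\xi^\perp\subset\mathfrak a$, and its roots are the $\alpha$ with $\alpha(\xi)=0$, with the same multiplicities. Write $y\mapsto\bar y$ for the orthogonal projection to $\xi^\perp$.

A *datum* is a tuple $t=(\xi;w_1,\dots,w_n;\lambda)$ with $w_i\in W_\xi\backslash W$ and $\lambda\in\Lambda/(\Lambda\cap\xi^\perp)$. Put
$$f_t(\eta)=\Big\langle\xi,\ \sum_i w_i\eta_i-\lambda\Big\rangle,$$
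$$\operatorname{ind}(t)=\sum_{\alpha(\xi)>0}m_\alpha\big(\alpha(\lambda)-1+\#\{i:w_i^{-1}\alpha<0\}\big),\tag{1}$$
$$F_t=\big\{\eta\in(A^\circ)^n: f_t(\eta)=0,\ \ (\overline{w_1\eta_1},\dots,\overline{w_{n-1}\eta_{n-1}},\overline{w_n\eta_n-\lambda})\in\widetilde{\mathcal P}_n(X_\xi)\big\}.$$
These do not depend on the representatives. Call $t$ *admissible* if $\operatorname{ind}(t)=0$ and $F_t\neq\emptyset$.

**Theorem B.** *The map $t\mapsto\overline{F_t}$ is a bijection from admissible data to the facets of $\mathcal P_n(X)$ that meet $(A^\circ)^n$. The inequalities $f_t\ge0$, for $t$ admissible, form a complete and irredundant system for $\mathcal P_n(X)$ inside $A^n$.*

Only finitely many $f_t$ vanish somewhere on $A^n$, and $X_\xi$ has smaller rank than $X$. So this is a finite recursion, and it uses no cohomology. For $X=G$ it is a recursive description in terms of smaller groups, as asked for in [BK]. It differs in form from Horn's recursion: each step is a linear feasibility test, not a test at one distinguished point.

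By induction on the rank, *$\mathcal P_n(X)$ depends only on $R$ and the ratios of the multiplicities.* Thus $SU(N)/SO(N)$, $SU(N)$ and $SU(2N)/Sp(N)$ have the same polytopes, and $E_6/F_4$ has those of $SU(3)$. Unlike in noncompact type, the ratios do matter, as Theorem C(b) shows.

As an example, take a sphere. Then $A=[0,1]$, $\Lambda=2\mathbb Z$, and $\operatorname{ind}(t)=0$ means $\lambda=1-|S|$, where $S=\{i:w_i=-1\}$. We recover the classical inequalities $\sum_{i\in S}\eta_i-\sum_{i\notin S}\eta_i\le|S|-1$ for $|S|$ odd.

Now let $N\ge 2p$. Write the Jordan angles between two $p$-planes in $N$-space as $\pi\theta$, with
$$\theta\in\Sigma=\{\tfrac12\ge\theta_1\ge\dots\ge\theta_p\ge0\},$$
and put $\hat\theta=(\theta_1,\dots,\theta_p,0,\dots,0,-\theta_p,\dots,-\theta_1)\in\mathbb R^N$. Say that $(\theta^1,\dots,\theta^n)\in\Sigma^n$ *occurs in* $\mathbb F^N$ if there are $p$-planes $V_i\subset\mathbb F^N$, $i\in\mathbb Z/n$, with angles $\pi\theta^i$ between $V_i$ and $V_{i+1}$. For $J=\{j_1<\dots<j_r\}$, let $\Omega_J$ be the Schubert class of $\{V:\dim(V\cap\mathbb C^{j_a})\ge a\text{ for all }a\}$ in $\mathrm{Gr}_r(\mathbb C^N)$.

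**Theorem C.** *(a) A tuple in $\Sigma^n$ occurs in $\mathbb C^N$ if and only if*
$$\sum_{i=1}^n\sum_{j\in J_i}\hat\theta^i_j\le d$$
*whenever $0<r<N$ and the Gromov–Witten number $\langle\Omega_{J_1},\dots,\Omega_{J_n}\rangle_d$ of $\mathrm{Gr}_r(\mathbb C^N)$, with fixed marked points, is nonzero.*

*(b) Let $\mathbb F=\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $N\ge np$. A tuple in $\Sigma^n$ occurs in $\mathbb F^N$ if and only if there are complex $p\times p$ matrices with singular values $\theta^1,\dots,\theta^n$ and sum zero. For $n=3$ this equivalence fails whenever $2p\le N<3p$.*

Read Neretin's conjecture as saying that angles obey exactly the inequalities of the flat problem. Then it holds if and only if $N\ge3p$.

Section 3 proves the real convexity theorem. Section 4 proves convexity for polygons whose vertices may lie in different symmetric spaces of $U$. Sections 5 and 6 prove Theorems A and B, Section 7 treats twisted conjugacy classes, and Section 8 proves Theorem C. Polygons in a finite quotient of $X$ lift vertex by vertex, so the results also determine their side lengths.

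Several ideas come from earlier work. Comparing Hessians on a manifold and on its real locus is Duistermaat's idea [Du]. Locating facets by Hessians at reducible configurations goes back to Horn [Ho] and Knutson–Tao–Woodward [KTW]; compare Brion [Br]. The quadratic form in Lemma 5.1 is the Maslov form of Thomas [Th], and angle formulas for its signature are classical [CLM].

## 2. Real alcoves

Fix an invariant inner product on $\mathfrak u$ that is preserved by all automorphisms considered. For an automorphism $\kappa$, the group $U$ acts by conjugation on the coset $U\kappa\subset U\rtimes\operatorname{Aut}(U)$. We use the following standard facts (see [Me, §2]).

* The orbit space is a compact Euclidean polytope $\mathfrak A$. Let $\delta:U\kappa\to\mathfrak A$ be the quotient map.
* The centralizer $U^q$ of $q\in U\kappa$ is connected (Steinberg).
* A maximal abelian subalgebra $\mathfrak t\subset\mathfrak u^q$ carries a locally finite arrangement of affine walls. The walls through $y$ are the translates of the root hyperplanes of $(\mathfrak u^{e^yq},\mathfrak t)$. The map $y\mapsto\delta(e^yq)$ sends each closed alcove isometrically onto $\mathfrak A$.

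Let $\sigma$ be an involution with $\sigma\kappa^{-1}\sigma=\kappa$, and define $K$ and $\mathfrak p$ as before. Then $\iota(q)=\sigma q^{-1}\sigma$ is an isometric involution of $U\kappa$. Let $Q$ be any component of its fixed set. Put $A=\delta(Q)$, and let $A^\circ$ denote its relative interior. The next lemma is a form of the structure theory for pairs of involutions [Ma].

**Lemma 2.1.** *Let $q\in Q$. Let $\mathfrak a\subset\mathfrak u^q\cap\mathfrak p$ be maximal abelian, and let $\mathfrak t\supset\mathfrak a$ be maximal abelian in $\mathfrak u^q$.*

*(a) There is a closed alcove $\mathfrak A_q\ni0$ of $\mathfrak t$ such that $\mathfrak A_q\cap\mathfrak a$ has nonempty interior in $\mathfrak a$ and is mapped onto $A$ by $y\mapsto\delta(e^yq)$. Hence $A$ is the intersection of $\mathfrak A$ with an affine subspace. Moreover $\delta$ induces a bijection $Q/K\to A$.*

*(b) If $\delta(q)\in A^\circ$, then $\mathfrak u^q\cap\mathfrak p=\mathfrak a$, and this space is central in $\mathfrak u^q$.*

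*Proof.* The submanifold $Q$ is totally geodesic and contains $e^{\mathfrak a}q$. In the right trivialization, $T_qQ$ is the $(-1)$-eigenspace $\mathfrak p'$ of the involution $\sigma'=\operatorname{Ad}(q\sigma)$. The tangent space to the $K$-orbit is $(1-\sigma')\mathfrak k$. Its orthogonal complement in $\mathfrak p'$ is $\mathfrak p\cap\mathfrak p'=\mathfrak u^q\cap\mathfrak p$. Taking shortest geodesics between orbits, we see that $\exp(\mathfrak u^q\cap\mathfrak p)q$ meets every $K$-orbit in $Q$. After conjugation by $K\cap U^q$, so does $e^{\mathfrak a}q$.

The walls not containing $\mathfrak a$ cut out hyperplanes in $\mathfrak a$. For $y\in\mathfrak a$, the space $\mathfrak a$ is maximal abelian in $\mathfrak u^{e^yq}\cap\mathfrak p$. The hyperplanes through $y$ are the translates of the restricted root hyperplanes of the symmetric pair $(\mathfrak u^{e^yq},\sigma)$. So the reflections in them are realized by $K\cap U^{e^yq}$, and they preserve the map $\mathfrak a\to Q/K$.

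Let $B\ni0$ be a closed chamber of this arrangement in $\mathfrak a$, and let $b$ be an interior point of $B$. In a fibre of $\mathfrak a\to Q/K$, a point nearest to $b$ lies in $B$, since otherwise a reflection would bring it nearer. So $B\to Q/K$ is onto.

The interior of $B$ lies in a single open face of the arrangement in $\mathfrak t$. Hence $B$ lies in a closed alcove $\mathfrak A_q$, and then $B=\mathfrak A_q\cap\mathfrak a$. Since $y\mapsto\delta(e^yq)$ is injective on $\mathfrak A_q$, (a) follows.

If $\delta(q)\in A^\circ$, no hyperplane passes through $0$. So $(\mathfrak u^q,\sigma)$ has no restricted roots, which gives (b). ∎

## 3. The real convexity theorem

Let $M$ be a compact connected quasi-Hamiltonian $U$-space with moment map $\Phi:M\to U\kappa$, in the sense of [AMM] for $\kappa=1$ and of [Me] in general. Put $\varphi=\delta\circ\Phi$. We use only two facts about such spaces, both in [Me, §4].

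**(Q1)** The fibres of $\Phi$ are connected, and $\varphi(M)$ is a convex polytope.

**(Q2)** Let $q\in U\kappa$, let $H=U^q$, and let $O\subset\mathfrak h$ be a small ball about $0$. Then $Y=\Phi^{-1}(e^Oq)$ is a submanifold and $U\times Y\to M$ is an open map. For a suitable symplectic form, $Y$ is a Hamiltonian $H$-manifold whose moment map $\Psi:Y\to\mathfrak h$ is given by $\Phi=e^\Psi q$.

**Theorem 3.1.** *Let $\beta$ be a smooth involution of $M$ with $\beta(ux)=\sigma(u)\beta(x)$ and $\Phi\circ\beta=\iota\circ\Phi$. Let $L$ be any component of $M^\beta$, let $Q$ be the component of $\operatorname{Fix}\iota$ containing $\Phi(L)$, and let $A=\delta(Q)$.*

*(a) $\varphi(L)=\varphi(M)\cap A$. In particular $\varphi(L)$ is a convex polytope.*

*(b) Let $\ell$ be an affine function on $A$. Every local minimum of $\ell\circ\varphi|_L$ lying over $A^\circ$ is a global minimum.*

For $\kappa=1$ and $Q\ni1$, part (a) is Schaffhauser's conjecture, in the componentwise form of his theorem. We do not need $\beta$ to reverse the two-form. Both parts follow from one proposition.

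**Proposition 3.2.** *Let $\zeta\in A$, let $x$ be a local minimum of $|\varphi-\zeta|$ on $L$, and put $\eta=\varphi(x)$. Then $\langle\eta'-\eta,\zeta-\eta\rangle\le0$ for all $\eta'\in\varphi(M)$.*

*Proof.* Put $q=\Phi(x)$ and use (Q2). Identify $\mathfrak A$ with the alcove $\mathfrak A_q$ of Lemma 2.1. Then $\eta$ becomes $0$, and $\zeta$ becomes a vector $\gamma\in\mathfrak A_q\cap\mathfrak p$.

Near $0$, the alcove $\mathfrak A_q$ coincides with a Weyl chamber of $\mathfrak h$, and this chamber contains $\gamma$. On $Y$ we have $\varphi=\Psi^+$, the conjugate of $\Psi$ in this chamber, and
$$\langle\Psi^+,\gamma\rangle=\max_{h\in H}\langle\Psi,\operatorname{Ad}_h\gamma\rangle.\tag{2}$$
The involution $\beta$ preserves $Y$, and $\Psi\circ\beta=-\sigma\Psi$. So $\psi=\langle\Psi,\gamma\rangle$ is $\beta$-invariant. By (2), $|\Psi-\gamma|\ge|\Psi^+-\gamma|$. The hypothesis therefore gives
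$$2\psi\le|\Psi|^2\quad\text{on }Y^\beta\text{ near }x.\tag{3}$$

*Step 1: the ideal $\mathfrak h'$ spanned by $\operatorname{Ad}_H\gamma$ lies in the stabilizer $\mathfrak h_x$.* By (3), $d\psi_x$ vanishes on the $(+1)$-eigenspace of $\beta$. By invariance it vanishes on the $(-1)$-eigenspace. Hence $\gamma\in\mathfrak h_x$.

For $k\in K\cap H$, the point $kx$ is another local minimum over $q$, so $\gamma\in\mathfrak h_{kx}$. Thus $\mathfrak h_x$ contains the span $\mathfrak p_0$ of $\operatorname{Ad}_{K\cap H}\gamma$. Let $\mathfrak p_1$ be the orthogonal complement of $\mathfrak p_0$ in $\mathfrak h\cap\mathfrak p$. The bracket $[\mathfrak p_0,\mathfrak p_1]$ lies in $\mathfrak h\cap\mathfrak k$ and is orthogonal to it, so it vanishes. It follows that $\mathfrak p_0+[\mathfrak p_0,\mathfrak p_0]$ is an ideal of $\mathfrak h$. This ideal contains $\gamma$ and lies in $\mathfrak h_x$, which proves Step 1.

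*Step 2: $x$ is a local maximum of $\psi$ on $Y$.* As a component of a moment map, $\psi$ is Morse–Bott, and the null space of its Hessian is the kernel of $\gamma$ on $T_xY$. Choose an inner product on $T_xY$ invariant under $H_x$ and $\beta$. Let $V$ be the sum of the positive eigenspaces of the Hessian. It is stable under $\beta$ and $\gamma$. On $V$, the operator $\gamma$ is invertible and anticommutes with $\beta$.

Suppose $V\ne0$. Then $V$ contains a nonzero $\beta$-fixed vector $v=\gamma v'$. The image of $d\Psi_x$ is $\mathfrak h_x^\perp\subset\mathfrak h'^\perp$, which commutes with the ideal $\mathfrak h'$. Hence $d\Psi_x(v)=[\gamma,d\Psi_x(v')]=0$. Along a curve in $Y^\beta$ with initial velocity $v$, we get $|\Psi|^2=O(s^4)$ and $\psi=cs^2+O(s^3)$ with $c>0$. This contradicts (3). So $V=0$.

*Step 3: from local to global.* Let $H'$ be the closure of the connected subgroup with Lie algebra $\mathfrak h'$. Then $\operatorname{Ad}_{H'}\gamma=\operatorname{Ad}_H\gamma$. For $z\in\Phi^{-1}(q)$ consider two conditions:

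(i) $\langle\Psi^+,\gamma\rangle\le0$ near $z$ in $Y$;

(ii) $z$ is fixed by $H'$ and is a local maximum of $\psi$.

If (i) holds, then by (2) every function $\langle\Psi,\operatorname{Ad}_h\gamma\rangle$ has a local maximum at $z$, which gives (ii). If (ii) holds, then $\psi\le0$ on an $H'$-invariant neighbourhood of $z$, and (2) gives (i).

Condition (i) is open. Condition (ii) is closed, because $\psi$ is Morse–Bott. They hold at $x$, and $\Phi^{-1}(q)$ is connected, so they hold on all of $\Phi^{-1}(q)$.

Thus $\langle\varphi,\gamma\rangle\le0$ on a neighbourhood of $\varphi^{-1}(\eta)=U\cdot\Phi^{-1}(q)$. Since $M$ is compact, the asserted inequality holds for all $\eta'\in\varphi(M)$ near $\eta$. Since $\varphi(M)$ is convex, it holds everywhere. ∎

*Proof of Theorem 3.1.* (a) Let $\zeta\in\varphi(M)\cap A$, and let $x$ minimize $|\varphi-\zeta|$ on $L$. The proposition with $\eta'=\zeta$ gives $\varphi(x)=\zeta$. The other inclusion is clear.

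(b) Let $x$ be the local minimum and $v$ the gradient of $\ell$ along $A$. For small $\epsilon>0$, the point $\zeta=\varphi(x)-\epsilon v$ lies in $A$. On $L$,
$$|\varphi-\zeta|^2=|\varphi-\varphi(x)|^2+2\epsilon\big(\ell\varphi-\ell\varphi(x)\big)+\epsilon^2|v|^2,$$
and this has a local minimum at $x$. The proposition gives $\ell\ge\ell\varphi(x)$ on $\varphi(L)$. ∎

## 4. Polygons as a real locus

Let $\sigma_1,\dots,\sigma_n$ be arbitrary involutions of $U$, with indices modulo $n\ge3$. Identify $X_i=U/U^{\sigma_i}$ with the conjugacy class of $\sigma_i$ in $U\sigma_i$. Points of $X_i$ are then elements of order at most two.

Put $\kappa_i=\sigma_{i+1}\sigma_i$, with quotient map $\delta_i:U\kappa_i\to\mathfrak A_i$. The set $Q_i=X_{i+1}\sigma_i$ is a component of the fixed set of $q\mapsto\sigma_iq^{-1}\sigma_i$, by the tangent space computation in Lemma 2.1. Put $A_i=\delta_i(Q_i)$. By Lemma 2.1,
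$$\mathbf d(x_i,x_{i+1}):=\delta_i(x_{i+1}x_i)\in A_i$$
is a complete invariant of the pair. When all $\sigma_i$ equal $\sigma$, this is the invariant of the introduction, because $e^{\eta/2}\sigma e^{-\eta/2}\sigma=e^\eta$.

A *polygon* is a point $x\in\prod X_i$. Its side lengths are $\mathbf d(x)=(\mathbf d(x_i,x_{i+1}))_i$. Let $\mathcal P$ be the set of all side lengths, and put
$$\mathcal C=\{(\delta_i(q_i))_i: q_i\in U\kappa_i,\ q_n\cdots q_1=1\}.$$

**Theorem 4.1.** *We have $\mathcal P=\mathcal C\cap\prod A_i$, and this set is a convex polytope. If $\ell$ is affine, every local minimum of $\ell\circ\mathbf d$ lying over $\prod A_i^\circ$ is a global minimum.*

*Proof.* Let $\widetilde M=\prod_i(U\sigma_i\times U)$. The group $U\times U$ acts freely by $(g,h)(z_i,a_i)=(gz_ih^{-1},ga_i)$. Let $M$ be the quotient. Let $U^n$ act on $M$ by $a_i\mapsto a_iu_i^{-1}$, and put
$$\Phi_i=a_i^{-1}z_{i+1}z_i^{-1}a_i\in U\kappa_i .$$

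Setting $q_i=z_{i+1}z_i^{-1}$ identifies $M$ with $\{(q_i,a_i):q_n\cdots q_1=1\}/U$. This is the twisted moduli space of the $n$-holed sphere with one base point on each boundary circle. By [Me, §3.2] it is a quasi-Hamiltonian $U^n$-space with moment map $\Phi$. It is compact and connected, and $\varphi(M)=\mathcal C$.

Define
$$\tilde\beta(z_i,a_i)=(z_i^{-1},\,z_i^{-1}a_i\sigma_i).$$
This is an involution of $\widetilde M$ that intertwines $(g,h)$ with $(h,g)$. So it descends to an involution $\beta$ of $M$. Substitution gives $\beta(um)=(\sigma_i(u_i))_i\,\beta(m)$ and $\Phi_i\circ\beta=\sigma_i\Phi_i^{-1}\sigma_i$.

The fixed set of $\tilde\beta$ is $\{z_i=a_i\sigma_ia_i^{-1}\}\cong U^n$. An equivariant submersion induces a submersion of fixed sets. So the image $L$ of this fixed set is open and closed in $M^\beta$, and is a component.

The maps $U^n\to L$ and $U^n\to\prod X_i$, $a\mapsto(a_i\sigma_ia_i^{-1})_i$, are surjective submersions. They pull back $\varphi$ and $\mathbf d$ to the same function. Now apply Theorem 3.1. ∎

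## 5. The Hessian is a Maslov form

For a unitary operator $g$ with eigenvalues $e^{2\pi it_j}$, $0\le t_j<1$, put $\operatorname{age}(g)=\sum t_j$.

**Lemma 5.1.** *Let $E$ be a Hermitian space of dimension $m$, with $\omega(a,b)=\operatorname{Re}\langle ia,b\rangle$. Let $s_1,\dots,s_n$ be antiunitary involutions with fixed spaces $L_i$. Suppose that no $g_i=s_{i+1}s_i$ has eigenvalue $1$. On*
$$\mathcal W=\{u\in E^n: u_i-u_{i-1}\in L_i\text{ for all }i\}$$
*consider the quadratic form $S(u)=\sum_i\omega(u_{i-1},u_i)$. Its kernel consists of the constant tuples, its rank is $(n-2)m$, and its number of positive squares is*
$$I(E)=\sum_i\operatorname{age}(g_i)-m .$$
*In particular $I(E)\ge0$.*

*Proof.* The $L_i$ are Lagrangian, and the hypothesis says that $L_i\cap L_{i+1}=0$. Put $k_i=u_i-u_{i-1}$. Modulo constants, $\mathcal W$ is the space $\{k\in\bigoplus L_i:\sum k_i=0\}$, of real dimension $(n-2)m$. Summation by parts shows that the polar form of $S$ is $\sum_i\omega(u_i,k_i')$.

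So $u$ is in the kernel exactly when there is $c\in E$ with $\omega(u_i-c,L_i)=0$ for all $i$, that is, $u_i-c\in L_i$. In that case $u_i-c\in L_i\cap L_{i+1}=0$. This gives the kernel and the rank.

The signature is therefore locally constant in $(L_i)$. So is $I(E)$, since it is continuous and $\det(g_n\cdots g_1)=1$ makes it an integer.

Let $n=3$. Writing $L_3$ as the graph of a symmetric form and diagonalizing, we see that the connected group $Sp(E,\omega)$ moves the triple to an orthogonal sum of triples of real lines in $\mathbb C$. So we may take $m=1$. The line $L_{i+1}$ is then $L_i$ rotated by $\pi\operatorname{age}(g_i)$, and $S$ is twice the signed area of a triangle with sides parallel to the $L_i$. For a counterclockwise triangle these rotation angles are the exterior angles, so the ages sum to $2$. For a clockwise triangle they are the interior angles, so the ages sum to $1$. This is the claim.

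Let $n>3$. Perturb so that $L_{n-1}\cap L_1=0$. Consider the subspace $k_n=0$ and the subspace of tuples supported on $\{1,n-1,n\}$. They are complementary. They are also orthogonal: for the first we may take $u_{n-1}=u_n=0$ and $u_1=k_1$, and then the polar form is $\omega(k_1,k_1')=0$.

On these two subspaces, $S$ restricts to the forms of $(L_1,\dots,L_{n-1})$ and $(L_1,L_{n-1},L_n)$. The number $I$ is additive in the same way, because $\operatorname{age}(g)+\operatorname{age}(g^{-1})=m$ for $g=s_1s_{n-1}$. Induction finishes the proof. ∎

Call a polygon $x$ *regular* if $\mathbf d(x)\in\prod A_i^\circ$. Regular polygons form a dense open set. Put $s_i=\operatorname{Ad}x_i$, with eigenspaces $\mathfrak k_i$ and $\mathfrak p_i$, and put $q_i=x_{i+1}x_i$.

For regular $x$, Lemma 2.1 shows that $\mathfrak a_i(x)=\mathfrak p_i\cap\mathfrak p_{i+1}$ is central in $\mathfrak u^{q_i}$. It also identifies $\mathfrak a_i(x)$, isometrically and $U$-equivariantly, with the direction space of $A_i$, in such a way that
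$$\mathbf d(x_i,e^cx_{i+1})=\mathbf d(x_i,x_{i+1})+c\quad\text{for small }c\in\mathfrak a_i(x).$$
So a linear functional $\ell$ on the direction space of $\prod A_i$ corresponds to vectors $\xi_i(x)\in\mathfrak a_i(x)$. We regard $\ell$ as an affine function, up to a constant.

An *axis* of $x$ is a nonzero $\xi\in\bigcap_i\mathfrak p_i$. It determines the functional $\ell_\xi$ for which all $\xi_i(x)=\xi$. Let $\mathfrak n_\xi\subset\mathfrak u_{\mathbb C}$ be the sum of the eigenspaces of $\operatorname{ad}\xi$ with eigenvalue in $i\mathbb R_{>0}$. Define the *index* of the axis by
$$\operatorname{ind}(x,\xi)=\sum_i\operatorname{age}(\operatorname{Ad}q_i|_{\mathfrak n_\xi})-\dim_{\mathbb C}\mathfrak n_\xi .\tag{4}$$

**Proposition 5.2.** *Let $\ell\neq0$. A regular polygon $x$ is critical for $\ell\circ\mathbf d$ if and only if $\ell=\ell_\xi$ for an axis $\xi$. In that case $\ell\circ\mathbf d$ is Morse–Bott near $x$, and its Hessian has rank $(n-2)\dim\mathfrak n_\xi$ and index $\operatorname{ind}(x,\xi)$.*

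*Proof.* The map
$$U\times\mathfrak a_i(x)\to X_i\times X_{i+1},\qquad(g,c)\mapsto g\cdot(x_i,e^cx_{i+1}),$$
has differential $(u,c)\mapsto((1-s_i)u,(1-s_{i+1})u+c)$ at $(1,0)$. This differential is onto $\mathfrak p_i\oplus\mathfrak p_{i+1}$. Indeed, a pair orthogonal to its image has the form $(y,-y)$ with $y\in\mathfrak a_i(x)$ and $y\perp\mathfrak a_i(x)$. In these coordinates the side length changes by $c$, and $\xi_i$ changes by $\operatorname{Ad}_g$. So both are smooth, and $\xi_i$ stays in one adjoint orbit.

Vary the polygon by $x_i(\tau)=e^{\tau y_i}x_i$ with $y_i\in\mathfrak p_i$, and put $f(\tau)=\ell(\mathbf d(x(\tau)))$. At each small $\tau$, write $(y_i,y_{i+1})=((1-s_i)u_i,(1-s_{i+1})u_i+c_i)$ as above. Then $\dot\xi_i=[u_i,\xi_i]$ and $\langle\xi_i,c_i\rangle=\langle\xi_i,y_{i+1}-y_i\rangle$. Hence
$$f'(\tau)=\sum_i\langle\xi_{i-1}(\tau)-\xi_i(\tau),y_i\rangle.\tag{5}$$
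Since $\xi_{i-1},\xi_i\in\mathfrak p_i$, the polygon is critical exactly when all $\xi_i$ equal one vector $\xi$.

Assume this. Put $D=\operatorname{ad}\xi$, $\mathfrak z=\ker D$ and $E=\mathfrak z^\perp$. Each $s_i$ anticommutes with $D$, so it preserves $\mathfrak z$ and $E$. Differentiating (5) gives
$$f''(0)=\sum_i\langle D(u_i-u_{i-1}),y_i\rangle.$$
Since $c_i\in\mathfrak z$, this depends only on the $E$-components of the $y_i$.

As $\xi$ is central in $\mathfrak u^{q_i}$, the operator $\operatorname{Ad}q_i=s_{i+1}s_i$ has no eigenvalue $1$ on $E$. So for $y_i\in E$ we have $c_i=0$, and there is a unique choice of $u_i\in E$. This identifies $\bigoplus(\mathfrak p_i\cap E)$ with the space $\mathcal W$ of Lemma 5.1, for $L_i=\mathfrak k_i\cap E$. Since $D(u_i-u_{i-1})\in\mathfrak p_i$ and $y_i=(1-s_i)u_i$,
$$f''(0)=2\sum_i\langle D(u_i-u_{i-1}),u_i\rangle=-2\sum_i\langle Du_{i-1},u_i\rangle .$$

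Write $D=J|D|$ on $E$. With the complex structure $J$ and the metric $\langle|D|\cdot,\cdot\rangle$, the space $E$ is Hermitian, the $s_i$ are antiunitary, and $\omega=\langle D\cdot,\cdot\rangle$. Also $(E,J)\cong\mathfrak n_\xi$, compatibly with the $q_i$. So $f''(0)=-2S$, and Lemma 5.1 gives the rank and the index.

The lemma also shows that the kernel of the Hessian is the tangent space to the family
$$(e^u\,e^{y_i}x_i\,e^{-u})_i,\qquad u\in E,\ y_i\in\mathfrak p_i\cap\mathfrak z\ \text{ small},$$
which is a submanifold near $x$. A polygon $x'=(e^{y_i}x_i)_i$ in this family still has axis $\xi$. So $\xi_i(x')$ commutes with $\xi$, is conjugate to $\xi$, and is close to $\xi$. Hence $\xi_i(x')=\xi$. The whole family therefore consists of critical points, which is the Morse–Bott property. ∎

**Corollary 5.3.** *The polytope $\mathcal P$ has nonempty interior in $\prod A_i$. A regular polygon minimizes $\ell\circ\mathbf d$, for $\ell\ne0$, if and only if $\ell=\ell_\xi$ for an axis of index zero.*

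*Proof.* Since $\mathfrak u$ is semisimple, $\mathfrak n_\xi\ne0$. So the Hessian at a regular critical point is never zero, and no $\ell\ne0$ is constant on $\mathcal P$. A Morse–Bott critical point is a local minimum exactly when its index is zero. By Theorem 4.1 it is then a global minimum. ∎

Theorem 4.1 and Corollary 5.3, with all $\sigma_i=\sigma$, prove Theorem A. The order of the factors is irrelevant there, because conjugacy classes commute as subsets.

## 6. Proof of Theorem B

Take all $\sigma_i=\sigma$. By the proof of Lemma 2.1, for $y,y'\in\mathfrak a$ the elements $e^y$ and $e^{y'}$ are conjugate under $U$, or equivalently under $K$, exactly when $y'\in(W\ltimes\Lambda)y$. In particular $\Lambda=\{\lambda\in\mathfrak a:e^\lambda=1\}$. Also,
$$(y_i)\in\widetilde{\mathcal P}_n(X)\iff k_1e^{y_1/2}\cdots k_ne^{y_n/2}\in K\text{ for some }k_i\in K.\tag{6}$$

Let $\xi\in\mathfrak a$ be dominant and nonzero, not necessarily fundamental. Let $Z$ be its centralizer, $U'=[Z,Z]$ and $K'=K\cap U'$. Then $\mathfrak a=\mathfrak a'\oplus\mathfrak c$, where $\mathfrak a'=\mathfrak a\cap\mathfrak u'$ and $\mathfrak c$ is the intersection of $\mathfrak p$ with the centre of $\mathfrak z$. We have $\dim\mathfrak c=1$ exactly when $\xi$ is a multiple of a fundamental coweight. Write $\bar y$ for the $\mathfrak a'$-component of $y$.

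Any polygon with an axis can be conjugated so that $x_1=\sigma$ and the axis is such a $\xi$.

**Lemma 6.1.** *Let $\eta\in(A^\circ)^n$ and let $\ell$ be a linear functional on $\mathfrak a^n$. The following are equivalent.*

*(a) Some polygon $x$ with $x_1=\sigma$ and side lengths $\eta$ has axis $\xi$, with $\ell_\xi=\ell$.*

*(b) There are $w_i\in W$ and $\lambda\in\Lambda$ such that $\ell(\eta')=\sum\langle\xi,w_i\eta'_i\rangle$, and the vectors $y_i=w_i\eta_i$ for $i<n$ and $y_n=w_n\eta_n-\lambda$ satisfy*
$$\sum_i y_i\perp\mathfrak c,\qquad(\bar y_i)\in\widetilde{\mathcal P}_n(U'/K').$$

*In this case $\operatorname{ind}(x,\xi)$ is given by the right side of (1).*

*Proof.* Assume (b). By (6) for $U'/K'$, choose $k_i\in K'$ with $\prod k_ie^{\bar y_i/2}\in K'$. Put
$$g_0=1,\qquad b_i=g_{i-1}k_i,\qquad g_i=b_ie^{y_i/2},\qquad x_{i+1}=g_i\sigma g_i^{-1}.\tag{7}$$
The $\mathfrak c$-components of the $y_i$ are central in $\mathfrak z$ and sum to zero. So $g_n\in K'$, and the polygon closes. It has side lengths $\eta$ and axis $\xi$. Moreover $q_i=b_ie^{y_i}b_i^{-1}$ with $b_i\in Z$, which gives $\ell_\xi=\ell$.

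The age of $q_i$ on $\mathfrak n_\xi$ is $\sum_{\alpha(\xi)>0}m_\alpha\{\alpha(w_i\eta_i)\}$, where braces denote the fractional part. Here $\{\alpha(w_i\eta_i)\}$ equals $\alpha(w_i\eta_i)$ if $w_i^{-1}\alpha>0$, and $\alpha(w_i\eta_i)+1$ otherwise. The functional $\sum_{\alpha(\xi)>0}m_\alpha\alpha$ vanishes on $\mathfrak a'$, because the semisimple algebra $\mathfrak u'$ acts on $\mathfrak n_\xi$ with trace zero. So it takes the same value on $\sum w_i\eta_i$ as on $\lambda$. This turns (4) into (1).

Assume (a). We construct a presentation (7) by induction. Suppose $x_i=g_{i-1}\sigma g_{i-1}^{-1}$ with $g_{i-1}\in Z$. Then $g_{i-1}^{-1}x_{i+1}g_{i-1}=e^y\sigma$ for some $y\in\operatorname{Ad}_K\eta_i$. The common $(-1)$-eigenspace of the regular pair $(\sigma,e^y\sigma)$ is abelian and contains both $y$ and $\xi$. So $y\in\mathfrak z\cap\mathfrak p$. Hence $y=\operatorname{Ad}_{k_i}y_i$ with $k_i\in K'$ and $y_i\in\mathfrak a$, and necessarily $y_i=w_i\eta_i$ for some $w_i\in W$. This defines $g_i$.

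The polygon closes, so $g_n\in K$. Write $g_n=ge^{c/2}$, where $g\in U'$ and $c$ is the $\mathfrak c$-component of $\sum y_i$. The equation $\sigma(g_n)=g_n$ gives $e^c=g^{-1}\sigma(g)$. The right side is $K'$-conjugate to some $e^{c'}$ with $c'\in\mathfrak a'$, and the left side is central in $Z$. So $e^c=e^{c'}$, and $\lambda=c-c'$ lies in $\Lambda$.

Replace $y_n$ by $y_n-\lambda$. Since $e^{\lambda/2}\in K$, the polygon is unchanged. Now $\sum y_i\perp\mathfrak c$ and $g_n=\prod k_ie^{\bar y_i/2}\in K'$. Together with the first part of the proof, this gives (b) and the index formula. ∎

*An admissible datum gives a facet.* Let $t$ be admissible and $\eta\in F_t$. By Lemma 6.1 and Corollary 5.3, $\eta$ lies in $\mathcal P_n(X)$ and minimizes $f_t$ there. So $f_t\ge0$ on $\mathcal P_n(X)$, with equality on $F_t$.

The affine map
$$\eta\mapsto(\overline{w_1\eta_1},\dots,\overline{w_{n-1}\eta_{n-1}},\overline{w_n\eta_n-\lambda})$$
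sends the hyperplane $\{f_t=0\}$ onto $(\xi^\perp)^n$. By Theorem A, $\widetilde{\mathcal P}_n(X_\xi)$ is the closure of its interior. (If $X$ has rank one, both sets are a point.) Since $(A^\circ)^n$ is open, the nonempty set $F_t$ has interior points in the hyperplane. So $f_t$ defines a facet.

*Every facet arises exactly once.* Let $F$ be a facet meeting $(A^\circ)^n$, with inner normal $\ell=(\ell_1,\dots,\ell_n)\in\mathfrak a^n$. Let $\eta\in F\cap(A^\circ)^n$. A polygon with side lengths $\eta$ minimizes $\ell\circ\mathbf d$, so it has an axis $\xi$ of index zero with $\ell_\xi=\ell$. After conjugation, Lemma 6.1 applies and gives $\ell_i=w_i^{-1}\xi$. Thus the dominant vector $\xi$ and the cosets $W_\xi w_i$ depend only on $\ell$.

The lemma also gives $\sum w_i\eta_i\in\Lambda+\mathfrak a'$. So $F\cap(A^\circ)^n$ lies in a countable union of affine subspaces of codimension $\dim\mathfrak c$. This forces $\dim\mathfrak c=1$. Rescale $\ell$ so that $\xi$ is a fundamental coweight.

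The equation of $F$ now determines $\langle\xi,\lambda\rangle$, and hence the class of $\lambda$. We obtain a unique datum $t$ such that $f_t\ge0$ is the inequality of $F$. It is admissible, and $F\cap(A^\circ)^n\subset F_t$. The reverse inclusion was shown above. ∎

## 7. Twisted conjugacy classes

Let $G$ be compact, connected and simply connected, with Cartan subalgebra $\mathfrak t$. Let $\kappa_1,\dots,\kappa_n$ be diagram automorphisms with $\kappa_n\cdots\kappa_1=1$, and let $\Gamma$ be the group they generate. Let $\mathfrak A_i\subset\mathfrak t^{\kappa_i}$ and $\widetilde W_i$ be the alcove and the affine Weyl group of $G\kappa_i$.

Let $\widetilde{\mathcal C}(G)$ be the set of $(y_i)\in\prod\mathfrak t^{\kappa_i}$ such that some $G$-conjugates $q_i$ of the $e^{y_i}\kappa_i$ satisfy $q_n\cdots q_1=1$. Put $\mathcal C(G)=\widetilde{\mathcal C}(G)\cap\prod\mathfrak A_i$. Up to relabelling by diagram automorphisms, these are the polytopes of [Me, Theorem 1.1]. After absorbing inner automorphisms, they include the polytopes $\mathcal C$ of Section 4.

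Let $\xi$ be the sum of the fundamental coweights in one $\Gamma$-orbit. Let $G_\xi$ be the commutator subgroup of its centralizer, and let $y\mapsto\bar y$ be the projection $\mathfrak t\to\mathfrak t\cap\mathfrak g_\xi$. For $w\in\prod\widetilde W_i$, call $(\xi,w)$ *admissible* if some $\eta\in\prod\mathfrak A_i^\circ$ satisfies
$$\sum_i\langle\xi,w_i\eta_i\rangle=0,\qquad(\overline{w_i\eta_i})_i\in\widetilde{\mathcal C}(G_\xi),\qquad\sum_i\operatorname{age}(e^{w_i\eta_i}\kappa_i|_{\mathfrak n_\xi})=\dim\mathfrak n_\xi .$$
Given the first equation, the sum of ages does not depend on $\eta$, by the trace argument of Lemma 6.1.

**Theorem 7.1.** *The polytope $\mathcal C(G)$ has nonempty interior. Its facets meeting $\prod\mathfrak A_i^\circ$ are given exactly by the inequalities $\sum_i\langle\xi,w_i\eta_i\rangle\ge0$ with $(\xi,w)$ admissible.*

Different $w$ may give the same inequality.

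*Proof.* Choose $\tau_i\in\Gamma$ with $\kappa_i=\tau_{i+1}\tau_i^{-1}$. Put $U=G\times G$ and $\sigma_i=(\tau_i,\tau_i^{-1})\varepsilon$, where $\varepsilon$ exchanges the two factors. The points of $X_i$ are the elements $x_i=(z_i,z_i^{-1})\varepsilon$ with $z_i\in G\tau_i$. With $q_i=z_{i+1}z_i^{-1}$ we have
$$x_{i+1}x_i=(q_i,\ z_i^{-1}q_i^{-1}z_i).$$
So the first projection identifies $A_i$ affinely with $\mathfrak A_i$, and $\mathcal P$ with $\mathcal C(G)$.

The axes are the vectors $(\xi,-\operatorname{Ad}_{z_1}^{-1}\xi)$, where $\xi\ne0$ is fixed by all $q_i$. The two factors contribute equally to (4). Corollary 5.3 therefore gives two conclusions. First, $\mathcal C(G)$ has nonempty interior. Second, a regular tuple $(q_i)$ minimizes a nonzero functional exactly when that functional comes from a common fixed vector $\xi$ with $\sum\operatorname{age}(q_i|_{\mathfrak n_\xi})=\dim\mathfrak n_\xi$.

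Conjugate so that $\xi$ is dominant. Then $\kappa_i\xi$ is dominant and conjugate to $\xi$, so $\xi$ is $\Gamma$-fixed. Hence $q_i\in Z\kappa_i$, where $Z$ is the centralizer of $\xi$.

The universal cover of $Z$ is $\widetilde Z=G_\xi\times\mathfrak c$, where $\mathfrak c$ is now the centre of $\mathfrak z$. Lift $q_1,\dots,q_{n-1}$ to $\widetilde Z\rtimes\Gamma$ arbitrarily, and lift $q_n$ so that the product is $1$. Each lift is $\widetilde Z$-conjugate to some $e^{y_i}\kappa_i$, and $y_i=w_i\eta_i$ with $w_i\in\widetilde W_i$. The functional defined by $\xi$ is, up to a positive factor, the linear part of $\sum\langle\xi,w_i\,\cdot\,\rangle$.

In the abelian factor $\mathfrak c$, the twisted classes are the cosets of $(1-\kappa_i)\mathfrak c$. Their product is a coset of
$$\sum_i\kappa_n\cdots\kappa_{i+1}(1-\kappa_i)\mathfrak c=\mathfrak c\cap(\mathfrak c^\Gamma)^\perp.$$
So the $e^{y_i}\kappa_i$ have $\widetilde Z$-conjugates with product $1$ if and only if $\sum y_i\perp\mathfrak c^\Gamma$ and $(\bar y_i)\in\widetilde{\mathcal C}(G_\xi)$.

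This replaces Lemma 6.1, and we conclude as in Section 6. An admissible pair gives a valid inequality. It gives a facet because $\widetilde{\mathcal C}(G_\xi)$ is the closure of its interior. Conversely, a facet cannot be covered by countably many affine subspaces of codimension at least two. So for a facet $\dim\mathfrak c^\Gamma=1$, which means that $\xi$ is a multiple of the sum over one $\Gamma$-orbit. ∎

## 8. Proof of Theorem C

**Part (a).** Take $U=SU(N)$ and $X=\mathrm{Gr}_p(\mathbb C^N)$, so that $A=\Sigma$. The element $x_{i+1}x_i$ is the product of the orthogonal reflections in $V_{i+1}$ and $V_i$. Its point in the alcove of $SU(N)$ is $\hat\theta^i$. By [AW, Be1], the listed inequalities hold exactly when the corresponding conjugacy classes contain matrices with product $1$. Now apply Theorem A.

For part (b) we need the tangent cone at the origin. Let $\mathcal P_n(\mathfrak p)$ be the set of tuples of dominant $\eta_i\in\mathfrak a$ such that $\sum Y_i=0$ for some $Y_i\in\operatorname{Ad}_K\eta_i$.

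**Lemma 8.1.** $\mathcal P_n(\mathfrak p)=\mathbb R_{\ge0}\,\mathcal P_n(X)$.

*Proof.* Let $\eta\in\mathcal P_n(X)$. Since $0\in\mathcal P_n(X)$, convexity gives $s\eta\in\mathcal P_n(X)$ for $0<s\le1$. By (6), $\prod e^{sY_i(s)/2}\in K$ for some $Y_i(s)\in\operatorname{Ad}_K\eta_i$. A subsequential limit as $s\to0$ satisfies $\sum Y_i\in\mathfrak k\cap\mathfrak p=0$.

Conversely, let $\sum Y_i=0$. Suppose first that no nonzero element of $\mathfrak p$ commutes with all the $Y_i$. Then $\sum[\mathfrak k,Y_i]=\mathfrak p$. In exponential coordinates at $o$, the map
$$(s,k_1,\dots,k_n)\longmapsto s^{-1}\log\Big(\prod_i e^{s\operatorname{Ad}_{k_i}Y_i/2}\,o\Big)\in\mathfrak p$$
extends smoothly to $s=0$, where it equals $\frac12\sum\operatorname{Ad}_{k_i}Y_i$. By the implicit function theorem it has a zero for every small $s$. So $s\eta\in\mathcal P_n(X)$ for small $s>0$.

Such tuples $(Y_i)$ form a Zariski open subset of $\{\sum Y_i=0\}$. This subset is nonempty: take $Y_1\in\mathfrak a$ regular, and take $Y_2$ with a nonzero component in every root space. So it is dense. Since $\mathbb R_{\ge0}\mathcal P_n(X)$ is a polyhedral cone, it is closed, and the lemma follows. ∎

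By [KLM, Theorems 1.1 and 1.2], the cone $\mathcal P_n(\mathfrak p)$ depends only on the Weyl group acting on $\mathfrak a$. It is therefore the same cone $\mathcal S$ for $\mathrm{Gr}_p(\mathbb C^{2p})$, for $\mathrm{Gr}_p(\mathbb H^N)$, and for the oriented Grassmannian $\mathrm{Gr}_p^+(\mathbb R^N)$ with $N>2p$. The first of these shows that $\mathcal S$ is the set of singular values of $n$ complex $p\times p$ matrices with sum zero.

**Necessity in (b).** Extension of scalars preserves angles. So a tuple that occurs in $\mathbb F^N$ lies in $\mathcal P_n(\mathrm{Gr}_p(\mathbb H^N))$, which is contained in $\mathcal S$ by Lemma 8.1.

**Sufficiency in (b).** It is enough to treat $\mathbb F=\mathbb R$. Any $n$ planes span at most $np$ dimensions, so we may assume $N>np$. Let $X=\mathrm{Gr}^+_p(\mathbb R^N)$ and $U=\mathrm{Spin}(N)$. The restricted roots are $\pm e_j$ and $\pm e_j\pm e_k$, and $\Sigma\subset A$. On $\Sigma$, the invariant $\mathbf d$ is the vector of angles divided by $\pi$.

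*Claim: every facet of $\mathcal P_n(X)$ that meets $(\Sigma^\circ)^n$ contains the origin.*

Let $t$ be the datum of the facet, with $\xi=e_1+\dots+e_r$. Take $(\theta^i)\in F_t\cap(\Sigma^\circ)^n$, and take the polygon $(V_i)$ with axis $\xi$ given by Lemma 6.1. Let $v$ run over the $nr$ numbers $(w_i\theta^i)_j$ with $j\le r$. They satisfy $0<|v|<\frac12$. Let $\nu$ be the number of negative ones, and put
$$d=\sum v=\langle\xi,\lambda\rangle=-f_t(0).$$
Since $0\in\mathcal P_n(X)$, we have $d\le0$.

Decompose $\mathbb C^N=E_+\oplus E_0\oplus E_-$ into eigenspaces of $\xi$, with $\dim E_+=r$. Then
$$\mathfrak n_\xi\cong(E_+\otimes E_0)\oplus{\textstyle\bigwedge}^2E_+ .$$
The reflection $R_i$ in $V_i$ anticommutes with $\xi$. So $R_i$ followed by complex conjugation is an antiunitary involution that preserves $E_+$ and $E_0$. The consecutive products of these involutions are the $q_i$. Their eigenvalues on $E_+$ are the numbers $e^{2\pi iv}$.

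Since $N>np$, there is a nonzero real vector $b$ orthogonal to all the $V_i$. The operator $\xi$ maps $V_i^\perp$ into $V_i$, so $\xi b\in V_1\cap V_2=0$. Thus $\mathbb Cb$ is a summand of $E_0$ that is stable under all the involutions and fixed pointwise by all the $q_i$. Consequently $E_+$ is a summand of $\mathfrak n_\xi$.

By Lemma 5.1, the number $I$ is nonnegative on each of the summands $E_+$, $E_+\otimes(E_0\cap b^\perp)$ and $\bigwedge^2E_+$. The three values add up to $\operatorname{ind}(t)=0$. Hence
$$0=I(E_+)=\sum\{v\}-r=d+\nu-r,\qquad I({\textstyle\bigwedge}^2E_+)=0 .$$

The eigenvalues of the $q_i$ on $\operatorname{Sym}^2E_+$ are those on $\bigwedge^2E_+$, together with the numbers $e^{4\pi iv}\ne1$. So Lemma 5.1 also applies to $\operatorname{Sym}^2E_+$. It gives
$$0\le I(\operatorname{Sym}^2E_+)=I({\textstyle\bigwedge}^2E_+)+\sum\{2v\}-r=2d+\nu-r=d .$$
Hence $d=0$, which proves the claim.

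Now suppose that $\theta\in\mathcal S\cap\Sigma^n$ is not in $\mathcal P_n(X)$. Choose an interior point $\theta_0$ of $\mathcal P_n(X)$ close enough to the origin to lie in $(\Sigma^\circ)^n$. The segment from $\theta_0$ to $\theta$ leaves $\mathcal P_n(X)$ at a point of $(\Sigma^\circ)^n$, through a facet whose inequality $\theta$ violates. By the claim this inequality is homogeneous, so by Lemma 8.1 it holds on $\mathcal S$. This is a contradiction.

**Sharpness.** The three scalar matrices $\frac12e^{2\pi ik/3}$, $k=0,1,2$, have sum zero, and all their singular values equal $\frac12$. The corresponding angles describe three mutually orthogonal $p$-planes. These exist only if $N\ge3p$. ∎
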